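\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diag}{diag}

\title{On nonnegative curvature of $7$-manifolds of type $r$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every smooth $7$-manifold of type $r$ with $r$ even or with $\pi_4=0$ admits a metric of nonnegative sectional curvature. This covers all manifolds homotopy equivalent to an Eschenburg space, and all manifolds homotopy equivalent to an $S^3$-bundle over $\CP^2$ with nonzero even Euler number. In the spin case the moduli space of such metrics has infinitely many path components. We first construct nonnegatively curved Seifert $S^3$-bundles over circle quotients of Brieskorn spheres and compute their Kreck-Stolz invariants. We then realize all the required invariants, using approximation in $SL_2$ and an evaluation of Dedekind sums.
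\end{abstract}

\section{Introduction}

The Eschenburg spaces \cite{Es}, among them the homogeneous Aloff-Wallach spaces, include infinitely many $7$-manifolds of positive sectional curvature. All of them are \emph{manifolds of type $r$} for some $r\ge 1$. By this we mean closed simply connected smooth $7$-manifolds $M$ such that
\begin{enumerate}
\item $H^2(M;\Z)\cong\Z$, with generator $u$;
\item $H^3(M;\Z)=0$;
\item $H^4(M;\Z)$ is cyclic of order $r$ and generated by $u^2$.
\end{enumerate}
Kreck and Stolz \cite{KS1,KS2} classified these manifolds up to diffeomorphism. Escher and Ziller \cite{EZ} studied them in order to see whether topology separates nonnegative from positive curvature. It is natural to ask which manifolds of type $r$ are nonnegatively curved at all.

So far this has been answered for particular families: biquotients, the cohomogeneity one manifolds of \cite{EU}, the circle bundles of \cite{EZ}, and many $S^3$-bundles over $\CP^2$. For the last family we use the notation of Liu \cite{Liu}, who gave its homotopy classification. Thus $M_{k,l}$ and $M'_{k,l}$ are the sphere bundles of the rank $4$ bundles with Euler number $l$ and Pontrjagin number $4k-2l$ and $4k-2l+1$, respectively. They have type $|l|$ if $l\neq0$. Grove and Ziller \cite{GZ2} obtained nonnegative curvature on all $M'_{k,l}$. Their method reaches $M_{k,l}$ when each of $k$ and $k-l$ is even or a square.

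For homotopy $7$-spheres the answer is complete. Goette, Kerin and Shankar \cite{GKS}, extending \cite{GZ1}, showed that all of them are nonnegatively curved, and He, Liu and Yau \cite{HLY} recently constructed positive curvature on them. In this paper we prove the counterpart of the theorem of \cite{GKS} for all manifolds of type $r$ with $r$ even or $\pi_4=0$ (Theorem \ref{main}). No condition is placed on the linking form, the Pontrjagin class or the smooth structure.

\emph{Convention}. Manifolds are smooth and oriented. Cohomology has integer coefficients unless others are shown. We write $\bi,\bj,\bk$ for the quaternion units and $i$ for the complex unit.

\subsection{Rank $4$ real vector bundles over Brieskorn spheres}\label{construction}

Fix positive odd integers $m,n,\kappa,d$ with
\begin{equation}\label{base}
\gcd(m,n)=1,\qquad m+n=2d\kappa .
\end{equation}
Then $m,n,\kappa$ are pairwise coprime and $c=(m-n)/4$ is an integer. Put $N=\kappa mn$. Since $d$ is odd, the Brieskorn manifold
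\[
B=\{(w_0,w)\in S^7\subset\C\oplus(\operatorname{Im}\mathbb H\otimes\C)\ :\ w_0^d+w_1^2+w_2^2+w_3^2=0\}
\]
is a homotopy $5$-sphere \cite{Br}. The group $G=S^3\times S^1$ acts on it with cohomogeneity one by $(g,\lambda)(w_0,w)=(\lambda^2w_0,\lambda^d gwg^{-1})$. The points $(-s,\alpha\bi-i\beta\bk)\in B$ with $s,\alpha,\beta\ge0$ form an arc meeting each orbit once. The isotropy groups at the end $\beta=0$, at the end $s=0$, and in between are
\[
K_-=\{(e^{\bi\theta},1)\}\cup\{(\bj e^{\bi\theta},-1)\},\quad
K_+=\{(e^{\bj d\theta},e^{2i\theta})\},\quad
H=\langle(\bj,-1)\rangle .
\]
Both $K_\pm/H$ are circles.

Write $[g_1,g_2]\in SO(4)$ for the map $v\mapsto g_1vg_2^{-1}$ of $\mathbb H$. For integers $p,q,x,y$ with $p$ even and $q$ odd, define $\rho_\pm\colon K_\pm\to SO(4)$ by
\begin{gather*}
\rho_-(e^{\bi\theta},1)=[e^{\bi(y+x)\theta},e^{\bi(y-x)\theta}],\qquad \rho_-(\bj,-1)=[\bj,\bj],\\
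\rho_+(e^{\bj d\theta},e^{2i\theta})=[e^{\bj(q+p)\theta},e^{\bj(q-p)\theta}].
\end{gather*}
Setting $\theta=\pi/2$ in the second line shows that $\rho_+$ and $\rho_-$ agree on $H$. As in \cite{GZ1}, their graphs form the group diagram of a cohomogeneity one $(G\times SO(4))$-manifold $Q$, which is a principal $SO(4)$-bundle over $B$. Let $V\to B$ be the associated oriented $G$-vector bundle. On the fibers over the two ends of the arc, the identity component of $K_-$ has weights $(2x,2y)$ and $K_+$ has weights $(2p,2q)$.

Let $T=\{(e^{\bi c\theta},e^{i\kappa\theta})\}\subset G$. We assume that
\begin{equation}\label{det}
\kappa^2pq-mn\,xy=r>0,\qquad \gcd(r,N)=1,
\end{equation}
and define
\[
M(m,n,\kappa;p,q,x,y)=S(V)/T .
\]
We show in Section \ref{seifert} that this is a nonnegatively curved manifold of type $r$.

\subsection{Existence Results}

\begin{theorem}\label{main}
Let $M$ be a manifold of type $r$, spin or not. If $r$ is even or $\pi_4(M)=0$, then $M$ is diffeomorphic to some $M(m,n,\kappa;p,q,x,y)$. In particular, $M$ admits a metric of nonnegative sectional curvature.
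\end{theorem}

\begin{theorem}\label{moduli}
If in addition $M$ is spin, then the moduli space of metrics of nonnegative sectional curvature on $M$ has infinitely many path components. So does the moduli space of metrics of positive Ricci curvature.
\end{theorem}

\begin{corollary}\label{cor}
A closed manifold admits nonnegative sectional curvature if it is homotopy equivalent to one of the following:
\begin{enumerate}
\item an Eschenburg space;
\item $M'_{k,l}$ with $l\ne0$;
\item $M_{k,l}$ with $l\ne0$ even.
\end{enumerate}
In the first two cases the conclusion of Theorem \ref{moduli} holds as well.
\end{corollary}

For example, the corollary applies to the connected sum of any Eschenburg space with any homotopy sphere. It also applies to the bundles $M_{k,l}$ with $k$ odd and $l\neq 0$ even. The conclusion of Theorem \ref{moduli} was previously known for certain homogeneous spaces \cite{KS3,DKT}. Goodman \cite{Go1} proved it for the $M'_{k,l}$ and for the spin circle bundles treated in \cite{EZ}, which include the Aloff-Wallach spaces and a further family of Eschenburg spaces. Here it follows for every Eschenburg space.

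The metrics come from the theorem of Grove and Ziller \cite{GZ1}. The idea of reaching new manifolds through Seifert bundles, whose invariants involve Dedekind sums, is due to Goette, Kerin and Shankar \cite{GKS}. Orbifold coboundaries were used to study moduli spaces by Goodman \cite{Go2}. The new ingredients are the family of Section \ref{construction} and the proof that it attains all the required invariants. Roughly, $N$ controls the linking form, $(p,q,x,y)$ controls the Pontrjagin class, and the isotropy representation at one singular point controls the smooth structure. The theorems are proved in Section \ref{realization}.

\section{Kreck-Stolz Invariants and Their Range}

Let $M$ be of type $r$. Put $\eps=0$ if $M$ is spin and $\eps=1$ otherwise. By \cite{KS1,KS2} there is a \emph{coboundary} $(W,z)$: a compact $8$-manifold $W$ with $\partial W=M$, and a class $z\in H^2(W)$ with $z|_M=u$ and $w_2(W)=\eps z \bmod 2$. Since $H^4(W,M;\Q)\cong H^4(W;\Q)$, the numbers $p_1^2,\ z^2p_1,\ z^4\in\Q$ are defined. Set
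\[
S_1=\frac{p_1^2-4\sign(W)}{896}-\eps\,\frac{2z^2p_1-z^4}{384},
\]
and
\begin{align*}
\text{spin case:}\qquad& S_2=\frac{2z^4-z^2p_1}{48},& S_3&=4S_2+\frac{z^4}{2};\\
\text{nonspin case:}\qquad& S_2=\frac{5z^4-z^2p_1}{24},& S_3&=3S_2+z^4.
\end{align*}
The classes $s_i(M)=S_i\bmod\Z$ do not depend on the choices.

\begin{theorem}[Kreck-Stolz \cite{KS2}]\label{KS}
Two manifolds of type $r$ with the same $\eps$ are orientation-preservingly diffeomorphic if and only if they have the same $s_1,s_2,s_3$.
\end{theorem}

Let $L$ be the line bundle with $c_1(L)=z$. The bundle $TW\oplus L^{\oplus\eps}$ is spin. Its spin characteristic class $\chi$ satisfies $2\chi=p_1+\eps z^2$ and reduces mod $2$ to $w_4(W)+w_2(W)^2$, the fourth Wu class. Put
\[
a=r\cdot z^4,\qquad b=r\cdot z^2\chi .
\]
Then
\begin{equation}\label{ab}
S_2=(1+\eps)\frac{(1+2\eps)a-b}{24r},\qquad S_3-(4-\eps)S_2=(1+\eps)\frac{a}{2r}.
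\end{equation}

Regard $u$ as an inclusion $M\to\CP^\infty$. The group $H^4(\CP^\infty,M)$ is infinite cyclic, generated by a class $v_0$ which maps to $r$ times the square of the generator. We call $M$ \emph{admissible} if $r$ is even or $Sq^2v_0\neq0$ in $H^6(\CP^\infty,M;\Z_2)$. This property depends only on the homotopy type of $M$.

\begin{lemma}\label{range}
\begin{enumerate}
\item $a$ and $b$ are integers, $\gcd(a,r)=1$, and $b\equiv ra\pmod 2$.
\item $Sq^2v_0\ne0$ if and only if $\eps=0$ and $a$ is odd.
\item If $\pi_4(M)=0$, then $M$ is admissible.
\item $28s_1(M)$ is determined by $r$, $\eps$, $s_2(M)$ and $s_3(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v\in H^4(W,M)$ be the pullback of $v_0$. It maps to $rz^2$. Evaluation on $[W,M]$ gives $vz^2=a$, $v\chi=b$ and $v^2=ra$. Hence $a,b\in\Z$, and Wu's formula gives $b\equiv ra \pmod 2$. Coprimality is proved together with (4).

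(2) The class $Sq^2v_0$ vanishes in $H^6(\CP^\infty;\Z_2)$. So it equals $\delta\varphi$ for a unique $\varphi\in H^5(M;\Z_2)\cong\Z_2$. By naturality, the Cartan formula and Wu's formula,
\[
\langle\varphi u,[M]\rangle=\langle Sq^2v\cdot z,[W,M]\rangle=\langle Sq^2(vz)+vz^2,[W,M]\rangle=(1+\eps)a\bmod 2 .
\]
By Poincar\'e duality the left side is nonzero exactly when $\varphi\ne0$.

(3) The pair $(\CP^\infty,M)$ is $3$-connected and $M$ is simply connected. By the Blakers-Massey theorem, $\pi_4(M)=\pi_5(\CP^\infty,M)$ surjects onto $\pi_5(\CP^\infty/M)$. The quotient is $3$-connected with $H_4=\Z$ and $H_5=0$. It therefore has a cell structure whose $6$-skeleton is $S^4$ with $6$-cells attached. If $Sq^2v_0=0$, all these cells are attached trivially and $\pi_5(\CP^\infty/M)=\Z_2$.

(4) By \eqref{ab}, $a\bmod r$ does not depend on the coboundary, so we are free to choose $W$. After surgery below the middle dimension \cite{Kr}, $W$ has the homology of $\CP^\infty\times BSpin$ in degrees $\le3$. In particular $H_3(W)=0$. Then $\Lambda=H^4(W,M)$ is a nondegenerate lattice with dual $\Lambda^*=H^4(W)$, and $\Lambda^*/\Lambda=H^4(M)$ is generated by $z^2$. The discriminant form is nonsingular, so $\gcd(a,r)=1$. The covector $\chi$ is characteristic, and van der Blij's formula \cite{vdB} reads
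\[
\sum_{j=0}^{r-1}\exp\Big(\pi i\,\frac{j^2a+jb}{r}\Big)=\sqrt r\,\exp\Big(2\pi i\,\frac{\sign(W)-\chi^2}{8}\Big).
\]
The left side depends only on $a/r$ and $(a+b)/2r$ modulo $\Z$. By \eqref{ab} these two classes are determined by $s_2$ and $s_3$. Hence so is $(\chi^2-\sign(W))/8\bmod\Z$. Finally,
\[
28S_1=\frac{\chi^2-\sign(W)}8+\eps\Big(5S_2-\frac ar\Big).\qedhere
\]
\end{proof}

\section{Seifert bundles and their invariants}\label{seifert}

We keep the notation of Section \ref{construction}, and write $M=S(V)/T$ and $W=D(V)/T$. Let $z$ be the generator of $H^2(BT)$. As $B$ is $4$-connected, $H^j_T(B)=H^j(BT)$ for $j\le4$.

In the coordinates $w_0$, $w_1$ and $w',w''=w_2\pm iw_3$, the equation of $B$ is $w_0^d+w_1^2+w'w''=0$. With a suitable choice of signs, $T$ acts on these coordinates with weights $2\kappa,\ d\kappa,\ m,\ n$. So $O=B/T$ is a quasismooth hypersurface of degree $2d\kappa$ in a weighted projective space. For the complex orientation,
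\[
\langle z^2,[O]\rangle=\frac{2d\kappa}{2\kappa\cdot d\kappa\cdot mn}=\frac1N .
\]
Also $p_1(TO)=\tau z^2$, where
\[
\tau=4\kappa^2+d^2\kappa^2+m^2+n^2-4d^2\kappa^2=4\kappa^2+d^2\kappa^2-2mn .
\]
Since $m\equiv n\pmod4$, we have $\tau\equiv3\pmod 8$. Define
\begin{equation}\label{P}
P=\tau+\kappa^2(p^2+q^2)-mn(x^2+y^2).
\end{equation}

\begin{lemma}\label{topology}
The circle $T$ acts freely on $S(V)$, and $M$ is a manifold of type $r$ with $\eps\equiv P\pmod 2$. The orbifold $W$ has at most three singular points. They have cyclic isotropy groups of orders $m,n,\kappa$, with weights
\[
\kappa\cdot(2,d,p,q),\qquad \kappa\cdot(2,d,p,q),\qquad (m,n,2cx,2cy),
\]
respectively. Moreover $w_2(W)=\eps z$, $\sign(W)=1$, and
\begin{equation}\label{numbers}
z^4=\frac1{Nr},\qquad z^2p_1=\frac P{Nr},\qquad p_1^2=\frac{P^2}{Nr}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{base}, only three $T$-orbits in $B$ can be exceptional. They are the $w'$-axis, the $w''$-axis and $\{w'=w''=0\}$, with isotropy groups $\Z_m$, $\Z_n$ and $\Z_\kappa$. The slice coordinates are $(w_0,w_1)$ for the first two and $(w',w'')$ for the third.

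The first two orbits lie in $G/K_+$. An isotropy element $\lambda\in T\cong S^1$ is conjugate in $G$ to $(e^{\bj d\theta},e^{2i\theta})$ with $e^{2i\theta}=\lambda^\kappa$. So it acts on $V$ with weights $(\kappa p,\kappa q)$. The third orbit passes through the point with isotropy group $K_-$. There $\lambda\in\Z_\kappa$ is the element $(\lambda^c,1)$ of $K_-$, and it acts on $V$ with weights $(2cx,2cy)$. By \eqref{det}, $pq$ is prime to $mn$ and $xy$ is prime to $\kappa$. Also $2c$ is prime to $\kappa$, because $m=d\kappa+2c$. Hence the action on $S(V)$ is free.

Next, $H^4_G(B;\Q)=H^4(BG;\Q)$ has a basis $Y^2,Z^2$, where $Y$ and $Z$ are the standard weights of the two factors of $G$. The pair $(Y,Z)$ restricts to $(s,0)$ on the identity component of $K_-$, to $(dt,2t)$ on $K_+$, and to $(cz,\kappa z)$ on $T$. Here $s$ and $t$ are the degree $2$ generators for the first two circles. A class with restrictions $4A_-s^2$ and $4A_+t^2$ is therefore $4A_-Y^2+(A_+-d^2A_-)Z^2$. As $d^2\kappa^2-4c^2=mn$, its image in $H_T^4(B;\Q)$ is $(\kappa^2A_+-mnA_-)z^2$. Since $H^4_T(B)$ is torsion free, we obtain
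\[
e(V)=rz^2,\qquad p_1(V)=\big(\kappa^2(p^2+q^2)-mn(x^2+y^2)\big)z^2
\]
in $H^4_T(B)$.

The manifold $M$ is simply connected and homotopy equivalent to the Borel construction of $S(V)$. The Gysin sequence of $V$ shows that $M$ has type $r$, with $u=z|_M$. From $TW=TO\oplus V$ we get $p_1(W)=Pz^2$. The relation $p_1\equiv w_2^2\pmod 2$ then gives $w_2(W)=Pz\bmod 2$. Finally, the Thom class $U$ of $V$ spans $H^4(W,M;\Q)$, maps to $rz^2$, and satisfies $\langle Uz^2,[W,M]\rangle=1/N$. This gives the signature and \eqref{numbers}.
\end{proof}

\begin{lemma}\label{metric}
The orbifold $W$ has a metric of nonnegative sectional and positive scalar curvature which is a product near $M$. Its restriction to $M$ has the same two curvature properties.
\end{lemma}

\begin{proof}
Grove and Ziller \cite{GZ1} proved that a closed cohomogeneity one manifold whose singular orbits have codimension two has an invariant metric of nonnegative sectional curvature. This applies to $Q$. Give $D^4$ a torpedo metric. It is rotationally symmetric, nonnegatively curved and cylindrical near the boundary, and it has a positively curved plane at every point. By O'Neill's formula, $W=(Q\times D^4)/(T\times SO(4))$ is nonnegatively curved.

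The group $T\times SO(4)$ acts on $Q$ with finite isotropy groups, so each horizontal space projects onto the tangent space of $D^4$. A horizontal plane which projects onto a positively curved plane has positive curvature in $Q\times D^4$, and hence in $W$. So the scalar curvature is positive. The statement about $M$ follows from the product structure of the collar.
\end{proof}

For $h\ge1$ and integers $\omega_1,\dots,\omega_4$ prime to $h$, consider the Dedekind sum
\[
D(h;\omega_1,\dots,\omega_4)=\frac1h\sum_{j=1}^{h-1}\prod_{\nu=1}^4\cot\frac{\pi j\omega_\nu}{h}.
\]
It depends only on the weights mod $h$ and is odd in each of them. It is unchanged when all weights are multiplied by the same unit mod $h$.

We use Kawasaki's index theorems \cite{Ka1,Ka2} in the following form. Let $X$ be a closed oriented $8$-orbifold with isolated cyclic singularities. Then
\begin{equation}\label{sign}
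\sign(X)=\int_XL_2+\sum D(h;\omega_1,\dots,\omega_4),
\end{equation}
where the sum runs over the singular points. The index of a spin$^c$ Dirac operator twisted by a line bundle is the usual characteristic integral plus, for each singular point, a term of the form
\begin{equation}\label{dirac}
\frac1h\sum_{j=1}^{h-1}\frac{\zeta^{j\omega_0}}{\prod_{\nu=1}^4(1-\zeta^{-j\omega_\nu})},\qquad \zeta=e^{2\pi i/h},\quad\omega_0\in\Z .
\end{equation}
This number is Galois invariant, and the denominators are units of $\Z[\zeta,1/h]$. So it lies in $\Z[1/h]$.

\begin{proposition}\label{invariants}
Let $S_i(W)$ be computed from \eqref{numbers} and $\sign(W)=1$. Modulo $\Z[1/N]$ we have $s_2(M)\equiv S_2(W)$, $s_3(M)\equiv S_3(W)$ and
\[
s_1(M)\equiv S_1(W)+\frac{D(m;2,d,p,q)+D(n;2,d,p,q)+D(\kappa;m,n,2cx,2cy)}{224}.
\]
\end{proposition}

\begin{proof}
Choose a smooth coboundary $W'$ of $M$ and put $X=W\cup_M(-W')$. The line bundles glue. The spin structures on the tangent bundles plus $L^{\oplus\eps}$ also glue, because $M$ is simply connected. So $X$ is a spin$^c$ orbifold with canonical class $\eps z$. Since $H^3(M;\Q)=H^4(M;\Q)=0$, we have $S_i(X)=S_i(W)-S_i(W')$. Expanding the characteristic classes gives
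\begin{gather}
S_1(X)=\int_Xe^{\eps z/2}\hat A+\frac1{224}\Big(\int_XL_2-\sign(X)\Big),\label{S1}\\
S_2(X)=\int_X(e^z-1)e^{\eps z/2}\hat A,\qquad S_3(X)=\int_X(e^{2z}-1)e^{\eps z/2}\hat A.\notag
\end{gather}
By \eqref{dirac} the three integrals containing $\hat A$ lie in $\Z[1/N]$. Now apply \eqref{sign} and Lemma \ref{topology}.
\end{proof}

\section{Dedekind sums and smooth structures}

The next lemma will supply the $28$ possible values of $s_1$. Its proof uses the residue method of Zagier \cite{Za}. Let $\Z_{(14)}$ be the ring of rational numbers with denominator prime to $14$.

\begin{lemma}\label{dedekind}
There are a positive integer $\Pi$, divisible by $10$ but not by $4$ or $7$, and $28$ divisors $\beta$ of $\Pi$ with the following property. For every positive integer $m$ with
\begin{equation}\label{m}
m\equiv3\pmod 4,\qquad m\equiv2\pmod7,\qquad m\equiv1\pmod{\Pi/2},
\end{equation}
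the $28$ numbers $D(m;1,5,\Pi/\beta,\beta)$ are pairwise incongruent modulo $224\,\Z_{(14)}$.
\end{lemma}

\begin{proof}
Consider the $28$ residue classes modulo $560$ given by $\beta\equiv1,5,9$ or $13\pmod{16}$ together with one of the seven conditions
\[
\beta\equiv1\pmod{35},\qquad\text{or}\qquad \beta\equiv2\pmod5\ \text{ and }\ \beta\equiv j\pmod 7,\quad 1\le j\le6 .
\]
Choose a prime $\beta$ in each class. Let $\Pi$ be the product of $10$, these $28$ primes, and one further prime, chosen so that $\Pi$ is squarefree and $\Pi\equiv1\pmod7$. Put $\alpha=\Pi/\beta$ and $D=D(m;1,5,\alpha,\beta)$.

The function
\[
F_m(t)=\cot(mt)\cot(t)\cot(5t)\cot(\alpha t)\cot(\beta t)
\]
has period $\pi$ and tends to $\mp i$ as $\operatorname{Im}t\to\pm\infty$. So its residues modulo $\pi$ add up to $1$. The same holds for $F_1$. We compare the two sums.

The poles $\pi j/m\ne0$ contribute $D$ to the sum for $F_m$. Let $\sigma_1,\sigma_2$ be the first two elementary symmetric functions of $1,25,\alpha^2,\beta^2$, and put $K=7\sigma_2-\sigma_1^2$. Then
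\[
\operatorname{Res}_0F_m=\frac{K+5\sigma_1m^2-m^4}{225\,\Pi m}.
\]
Every other pole $t_0$ satisfies $\Pi t_0\in\pi\Z$. Since $m\equiv1\pmod\Pi$, it follows that $mt_0\equiv t_0\pmod\pi$. If $t_0$ is a simple pole, $F_m$ and $F_1$ thus have the same residue there. The only poles among these that need not be simple are $t_0=\pi j/5$, $1\le j\le 4$. At these points $\cot(5t)$ and $\cot(\alpha t)$ are singular, and
\[
\operatorname{Res}_{t_0}(F_m-F_1)=-\frac{m-1}{5\alpha}\csc^2(t_0)\cot(t_0)\cot(\beta t_0).
\]
Equating the two sums of residues gives
\begin{equation}\label{closed}
\frac{225\,\Pi m}{m-1}\,D=K-5m\sigma_1+m(m^2+m+1)+m\beta\gamma,
\end{equation}
where
\[
\gamma=45\sum_{j=1}^4\csc^2\frac{\pi j}5\,\cot\frac{\pi j}5\,\cot\frac{\pi j\beta}5=
\begin{cases}504,&\beta\equiv1\pmod5,\\ 72,&\beta\equiv2\pmod 5.\end{cases}
\]

By \eqref{m}, the factor in front of $D$ is a unit of $\Z_{(14)}$. Put $S=\alpha^2+\beta^2$, so that $\sigma_1=26+S$ and $\sigma_2=25+26S+\Pi^2$. Up to a term independent of $\beta$, the right side of \eqref{closed} is
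\[
\Phi(\beta)=-S^2+(130-5m)S+m\beta\gamma .
\]
It remains to show that $\Phi$ takes $28$ different values modulo $224=7\cdot 32$.

Modulo $7$ we have $130-5m\equiv1$, and $S\equiv\beta^2+\beta^{-2}$ is $2$ or $6$. In both cases $-S^2+S\equiv-2$. So $\Phi\equiv-2$ if $\beta\equiv1\pmod5$, and $\Phi\equiv-2+4\beta$ if $\beta\equiv2\pmod5$. Our seven classes modulo $35$ therefore give seven different values modulo $7$.

Now fix one of these classes and work modulo $32$. The term $m\beta\gamma$ is constant, since $8\mid\gamma$ and $\beta\equiv1\pmod4$. Since $\alpha\equiv2\pmod4$, we have $S\equiv4+\beta^2$. As $\beta$ runs through $1,5,9,13$ modulo $16$, we get $S\equiv5+8j$ with $j$ running through all residues modulo $4$. Then $\Phi\equiv\mathrm{const}+8j(120-5m)$. This takes four different values because $m$ is odd.
\end{proof}

\section{Realization and moduli spaces}\label{realization}

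In this section we realize every admissible manifold and deduce the results of the introduction. We write $\widehat\Z_\ell$ for the $\ell$-adic integers. The following lemma reduces \eqref{det} to a local problem.

\begin{lemma}\label{approx}
Let $J$ be a positive multiple of $N$. Suppose that for each prime $\ell\mid J$ we are given a solution $(p,q,x,y)\in\widehat\Z_\ell^{\,4}$ of $\kappa^2pq-mn\,xy=r$. Then there is an integer solution congruent to all of them modulo $J$.
\end{lemma}

\begin{proof}
The $\ell$-adic solution gives a matrix
\[
X_\ell=\begin{pmatrix}\kappa^2p&mn\,x\\ y&q\end{pmatrix}
\]
of determinant $r$. Let $\ell^{e_\ell}$ be its first elementary divisor, and put $r_1=\prod_{\ell\mid J}\ell^{e_\ell}$. Then $r_1\mid r$, and the Smith normal form gives
\[
X_\ell\in SL_2(\widehat\Z_\ell)\,\diag(r_1,r/r_1)\,SL_2(\widehat\Z_\ell)\qquad\text{for all }\ell\mid J .
\]
Put $J'=\kappa^2mnJ$. Since $SL_2(\Z)\to SL_2(\Z/J')$ is onto, some integer matrix of determinant $r$ is congruent to every $X_\ell$ modulo $J'$. The entries of its first row are divisible by $\kappa^2$ and by $mn$, respectively. It therefore yields the required solution.
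\end{proof}

\begin{proposition}\label{realize}
Every admissible manifold $M_0$ of type $r$ is diffeomorphic to some $M(m,n,\kappa;p,q,x,y)$ with $m>1$ and $\gcd(N,42r)=1$.
\end{proposition}

\begin{proof}
Let $\eps,a,b$ belong to $M_0$ and a smooth coboundary. By Lemma \ref{range}, $a$ is odd, $b\equiv r\pmod 2$, and $r$ is even if $\eps=1$. Put $R=2^7\cdot21\,r$. Choose $N_0$ prime to $R$ with $N_0a\equiv1\pmod{2r}$, and set
\[
P_0=2+3\eps-2N_0\big((1+2\eps)a-b\big).
\]
Then
\begin{equation}\label{P0}
P_0\equiv3\eps+2r\pmod4 .
\end{equation}

\emph{Step 1. A sufficient condition for $s_2$ and $s_3$.} Suppose that a member $M$ of our family satisfies
\begin{equation}\label{target}
N\equiv N_0,\qquad P\equiv P_0\pmod R .
\end{equation}
By Lemma \ref{topology} it has the same $\eps$ as $M_0$. From \eqref{numbers},
\[
S_2(W)=(1+\eps)\frac{2+3\eps-P}{48rN},\qquad S_3(W)-(4-\eps)S_2(W)=\frac{1+\eps}{2rN}.
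\]
Comparing with \eqref{ab} and using Proposition \ref{invariants}, we find $s_i(M)\equiv s_i(M_0)$ modulo $\Z[1/N]$ for $i=2,3$. Both sides have denominator dividing $24r$, which is prime to $N$. So $s_2$ and $s_3$ agree. By Lemma \ref{range}(4),
\begin{equation}\label{28}
s_1(M)-s_1(M_0)\in\tfrac1{28}\Z/\Z .
\end{equation}

\emph{Step 2. The base.} Choose an integer $\mu$ which is $1$ modulo every odd prime dividing $R$ and satisfies
\[
\mu\equiv1\pmod8\quad\text{if }\eps=0,\qquad \mu\equiv4-P_0-2r\pmod 8\quad\text{if }\eps=1 .
\]
By \eqref{P0}, $\mu\equiv1\pmod4$ in both cases. Let $\Pi$ be as in Lemma \ref{dedekind}, and let $m>R$ be a prime satisfying \eqref{m}. Since $-1$ is not a square modulo $m$, there are a sign $\eta=\pm1$ and an integer $\kappa>0$ with
\[
4\eta\Pi\kappa^2\equiv r\pmod m,\qquad \kappa\mu\equiv N_0\pmod R .
\]
Let $m^{-1}$ be an inverse of $m$ modulo $R$. Then $m+\mu m^{-1}\equiv2\pmod4$, so there is an odd $d>m$ with
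\[
2d\kappa\equiv m+\mu m^{-1}\pmod R,\qquad d\equiv10\pmod m .
\]
Put $n=2d\kappa-m$. Then \eqref{base} holds, $mn\equiv\mu\pmod R$, and $N\equiv N_0\pmod R$. In particular $N$ is prime to $42r$.

\emph{Step 3. Local solutions at primes $\ell\mid R$.} Put $p_\pm=q\pm p$ and $x_\pm=y\pm x$. The two equations $\kappa^2pq-mn\,xy=r$ and $P=P_0$ are together equivalent to
\begin{equation}\label{two}
\kappa^2p_\pm^2-mn\,x_\pm^2=t_\pm,\qquad t_\pm=P_0-\tau\pm2r .
\end{equation}
If $\ell$ is odd, $mn$ is the square of an $\ell$-adic unit. The form on the left is then hyperbolic and represents every element of $\widehat\Z_\ell$.

Let $\ell=2$, and recall that $\tau\equiv3\pmod8$. If $\eps=0$, then $t_\pm\equiv1\pmod4$ by \eqref{P0}. We choose $x_\pm\in\{0,2\}$ such that $t_\pm+mn\,x_\pm^2\equiv1\pmod8$. If $\eps=1$, then $r$ is even, and the same congruence holds with $x_\pm=1$ by the choice of $\mu$. In both cases \eqref{two} has solutions $p_\pm$ which are $2$-adic units. We choose their signs so that $p_+\equiv p_-\pmod4$. Then $p,q,x,y\in\widehat\Z_2$, with $p$ even and $q$ odd.

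\emph{Step 4. Local solutions at primes $\ell\mid N$.} Let $\beta$ be one of the $28$ divisors in Lemma \ref{dedekind}. We take
\[
(p,q,x,y)=
\begin{cases}
\big(1,\ r/\kappa^2,\ 0,\ 0\big),&\ell\mid n,\\
\big(0,\ 0,\ 1,\ -r/(mn)\big),&\ell\mid\kappa,\\
\big(2\Pi/\beta,\ r\beta/(2\Pi\kappa^2),\ 0,\ 0\big),&\ell=m .
\end{cases}
\]
Only the last solution depends on $\beta$. It has $q\equiv2\eta\beta\pmod m$.

\emph{Step 5. The invariant $s_1$.} Apply Lemma \ref{approx} with $J=RN$. For each $\beta$ we obtain a manifold $M_\beta$ of our family satisfying \eqref{target}. Consider the formula for $s_1(M_\beta)$ in Proposition \ref{invariants}. The term $S_1(W)$ is independent of $\beta$ modulo $\Z[1/N]$, because $P$ is fixed modulo $R$. The Dedekind sums at $n$ and $\kappa$ are independent of $\beta$. The remaining sum is
\[
D(m;2,d,p,q)=D(m;2,10,2\Pi/\beta,2\eta\beta)=\eta\,D(m;1,5,\Pi/\beta,\beta).
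\]
Since $\Z[1/N]\subset\Z_{(14)}$, Lemma \ref{dedekind} shows that the $28$ values $s_1(M_\beta)$ are distinct. By \eqref{28}, one of them is $s_1(M_0)$. For this $\beta$, Theorem \ref{KS} gives a diffeomorphism $M_\beta\cong M_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The manifold is admissible, by definition or by Lemma \ref{range}(3). Apply Proposition \ref{realize} and Lemma \ref{metric}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moduli}]
We use the method of Kreck and Stolz \cite{KS3}, with orbifold coboundaries as in \cite{Go2}. Let $M$ be any admissible spin manifold, and write it as in Proposition \ref{realize}. For $t\in\Z$, replace $p$ and $y$ by
\[
p+t\,RN\,mn\,x\qquad\text{and}\qquad y+t\,RN\,\kappa^2q .
\]
This preserves \eqref{det} and the residues of all parameters modulo $RN$. Denote the resulting objects by $M_t$, $W_t$ and $P_t$. By Proposition \ref{invariants}, the invariants $s_i(M_t)$ and $s_i(M)$ agree modulo $\Z[1/N]$. Their denominators involve only primes dividing $42r$, so they are equal, and $M_t\cong M$. Thus Lemma \ref{metric} gives metrics $g_t$ on $M$ of nonnegative sectional and positive scalar curvature.

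By \eqref{P}, $P_t$ is a polynomial in $t$, and the coefficient of $t^2$ is
\[
(RN\kappa)^2mn\,(mn\,x^2-\kappa^2q^2).
\]
This is nonzero because $m>1$ is prime to $\kappa q$. Hence $|P_t|\to\infty$ as $|t|\to\infty$.

Suppose that $g_t$ and $g_{t'}$ lie in one path component of the moduli space of metrics of positive scalar curvature. By Ebin's slice theorem, paths in the moduli space lift to paths of metrics (see \cite{KS3,DKT}). So $g_t$ is joined to a pullback of $g_{t'}$ by a path of metrics of positive scalar curvature. Such a path gives a metric of positive scalar curvature on a cylinder, which is a product near both ends \cite{GL}. Gluing in $W_t$ and $W_{t'}$, we obtain a closed spin orbifold $X$ of positive scalar curvature. Its Dirac index vanishes by the Lichnerowicz formula. By \eqref{sign}, \eqref{dirac} and \eqref{S1}, the number
\[
S_1(X)=S_1(W_t)\pm S_1(W_{t'})
\]
is bounded in terms of $m,n,\kappa$ alone. So $|P_t^2\pm P_{t'}^2|$ is bounded by a constant independent of $t$ and $t'$. Each path component therefore contains only finitely many $g_t$.

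We finish as in \cite{DKT,Go1}. On a closed simply connected manifold, the Ricci flow immediately deforms a metric of nonnegative sectional curvature to one of positive Ricci curvature \cite{BW}. It also preserves positive scalar curvature. Applied to a path, it shows that two of the $g_t$ which are joined through metrics of nonnegative sectional curvature are joined through metrics of positive scalar curvature. This proves the first assertion. Flowing each $g_t$ for a short time proves the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The two proofs above apply to all admissible manifolds, and type, admissibility and the spin condition are homotopy invariant. An Eschenburg space is spin of type $r$ and has $\pi_4=\pi_4(SU(3))=0$ (see \cite{EZ}). The disc bundle of $M'_{k,l}$ is a spin coboundary with $z^4=1/l$. So $a=\pm1$, and $M'_{k,l}$ is admissible by Lemma \ref{range}(2). For even $l\ne0$, the manifold $M_{k,l}$ is admissible by definition.
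\end{proof}

\begin{remark}
Our family consists exactly of the admissible manifolds. If $P$ is odd, then $xy$ and $pq$ are even, so $r$ is even. If $P$ is even, then Proposition \ref{invariants} and \eqref{ab} show that $a$ is odd. The manifolds of type $r$ that are not admissible have $r$ odd and $\pi_4\ne0$. They include $S^2\times S^5$ and the bundles $M_{k,l}$ with $l$ odd. We do not know whether all of them admit nonnegative curvature.
\end{remark}

\end{document}
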